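\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\av}{av}
\newcommand{\jmp}[1]{[\![#1]\!]}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\BR}{\mathbf R}\newcommand{\BT}{\mathbf T}
\newcommand{\BD}{\mathbf D}\newcommand{\BE}{\mathbf E}
\newcommand{\Bu}{\mathbf u}\newcommand{\Bn}{\mathbf n}
\newcommand{\CA}{\mathcal A}\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}\newcommand{\CV}{\mathcal V}
\newcommand{\CW}{\mathcal W}\newcommand{\CX}{\mathcal X}
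\newcommand{\CY}{\mathcal Y}\newcommand{\CZ}{\mathcal Z}
\newcommand{\HH}{\mathbb H}\newcommand{\QQ}{\mathbb Q}
\newcommand{\sfb}{\mathsf b}\newcommand{\sfd}{\mathsf d}
\newcommand{\sfe}{\mathsf e}\newcommand{\sfv}{\mathsf v}
\newcommand{\sfF}{\mathsf F}\newcommand{\sfH}{\mathsf H}
\newcommand{\sfN}{\mathsf N}\newcommand{\tr}{\mathsf T}
\newcommand{\BL}{\mathrm{BL}}
\numberwithin{equation}{section}

\begin{document}
\title[Inviscid limit of two-phase flows]{The inviscid limit of the two-phase Navier--Stokes equations with surface tension and gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in two dimensions the two-phase Navier--Stokes equations with fixed surface tension have solutions on a time interval independent of the viscosity $\nu$. As $\nu\to0$, these solutions converge to the capillary vortex sheet solving the two-fluid Euler equations. The initial interface is any analytic periodic embedded curve. The initial velocity is analytic on each side and may jump across the interface. No smallness or preparation of the data is required, and the densities, the viscosity ratio and gravity are arbitrary. In coordinates following the fluids, the velocity converges in $L_2$ at the optimal rate $\nu^{1/4}$.
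\end{abstract}
\maketitle

\section{Introduction}

We study two incompressible fluids which fill the cylinder $\Omega=\BT\times\BR$, $\BT=\BR/2\pi\mathbf Z$, and do not mix. They occupy the regions $\Omega_+(t)$ and $\Omega_-(t)$ above and below an embedded curve $\Gamma(t)$ winding once around $\Omega$. In $\Omega_\pm(t)$ the density is $\rho=\rho_\pm$ and the viscosity is $\nu\mu=\nu\mu_\pm$. Here $\rho_\pm,\mu_\pm>0$ are fixed and $\nu\in(0,1]$. The velocity $u$ and the pressure $p$ obey
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\rho(\pd_tu+u\cdot\nabla u)-\Dv(\nu\mu\BD(u)-pI)=-\rho\gamma_ae_2,\quad \dv u=0&&\text{in }\Omega_\pm(t),\\
&\jmp u=0,\quad-\jmp{(\nu\mu\BD(u)-pI)\Bn}=\sigma\kappa\Bn,\quad V_\Gamma=u\cdot\Bn&&\text{on }\Gamma(t).
\end{aligned}\right.
\end{equation}
In this system $\BD(u)=\nabla u+(\nabla u)^\tr$, the unit normal $\Bn$ points into $\Omega_+(t)$, and $\jmp f=f_+-f_-$. The curvature $\kappa$ is positive where $\Omega_+(t)$ is convex, and $V_\Gamma$ is the normal velocity. The constants $\sigma\ge0$ and $\gamma_a\in\BR$ are the surface tension coefficient and the acceleration of gravity. The formal limit as $\nu\to0$ is the vortex sheet problem
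\begin{equation}\label{E}
\left\{\begin{aligned}
&\rho(\pd_tu+u\cdot\nabla u)+\nabla p=-\rho\gamma_ae_2,\quad\dv u=0&&\text{in }\Omega_\pm(t),\\
&\jmp{u\cdot\Bn}=0,\quad\jmp p=\sigma\kappa,\quad V_\Gamma=u\cdot\Bn&&\text{on }\Gamma(t).
\end{aligned}\right.
\end{equation}

For fixed $\nu$, local solvability of the viscous problem was proved by Denisova \cite{De} and Pr\"uss and Simonett \cite{PS}. Global stability of the flat interface in a layer was proved in \cite{WTK}. For $\sigma>0$ the inviscid problem is locally well-posed \cite{Am,CCS,SZ}. The estimates of the viscous theory degenerate as $\nu\to0$, so they do not connect the two systems.

Our starting point is the work of Saito \cite{Sa} on the linearization of \eqref{NS} at the flat interface when $\rho_->\rho_+$. He showed that at a small wave number $A$ the boundary symbol has the zeros
\[
\pm ic_1A^{1/2}-c_2\sqrt\nu\,(1\pm i)A^{5/4}+O(A^{3/2}),\qquad c_1,c_2>0.
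\]
The first term is the frequency of an inviscid wave. The second is the effect of a viscous layer of thickness $\sqrt\nu$, across which the tangential velocity changes at leading order. We ask whether the nonlinear flow, with data of any size, is likewise a solution of \eqref{E} accompanied by a thin layer.

For one fluid with a free surface, the inviscid limit was proved by Masmoudi and Rousset \cite{MR}, and with surface tension by Elgindi and Lee \cite{EL} and Wang and Xin \cite{WX}. The velocity layer has small amplitude in that case. The layer in \eqref{NS} has amplitude of order one, as at a no-slip wall. At a wall, convergence is known for a short time and analytic data \cite{SC,NN,KVW}, and the layer can be unstable otherwise \cite{Gr}. For vortex sheets in a single fluid without capillarity, Caflisch and Sammartino \cite{CS} studied the viscous layer for prepared analytic data, and Sueur \cite{Su} gave conditional convergence criteria. Limits of thin inviscid layers are treated in \cite{BP,CLS,EFM}. We know of no earlier convergence theorem for \eqref{NS} with fixed $\sigma>0$ and general data.

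We prove such a theorem for analytic data. The difficulty is that the layer calls for analytic norms, whose decreasing radius absorbs the loss of one derivative, while capillary waves have order $3/2$. Commutators gain no derivative in analytic norms, so the usual symmetrization fails. The proof has three ingredients.
\begin{enumerate}[(i)]
\item We use coordinates in which every horizontal line is a material curve. Normal transport disappears, and the Prandtl equations need not be solved. Such foliations are the isopycnal coordinates of oceanography, and they were used for inviscid layers in \cite{BP,EFM}.
\item Following Hou, Lowengrub and Shelley \cite{HLS}, we parametrize the interface at constant speed. After a change of time, the capillary force has constant coefficients.
\item The coordinates vary rapidly across the layer. Nevertheless the inertia felt by the interface is a Fourier multiplier up to a smoothing operator (Lemma \ref{lem:id}). We isolate it by splitting off a potential flow and treating the tangential stress as a Lagrange multiplier.
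\end{enumerate}

Section 2 states the results, and Section 3 transforms the problem to a fixed domain. Section 4 sets up the function spaces. Section 5 analyzes the boundary operators. Section 6 constructs the Euler solution and an approximate viscous solution. Section 7 treats the linear problem uniformly in $\nu$, and Section 8 proves the main theorem.

\section{Notation and main results}
\subsection{Notation}
Points of $\Omega$ are written $(x,z)$. We put $\dot\Omega=\{z\ne0\}$, and $1_\pm$ is the indicator function of $\{\pm z>0\}$. Fourier modes in $x$ are indexed by $k\in\mathbf Z$. We write $\av$ for the mean in $x$. The operators $\pd_x^{-1}$, $|D|^{-1}$ and $\HH$ have the symbols $(ik)^{-1}$, $|k|^{-1}$ and $i\operatorname{sgn}k$, all set to zero at $k=0$. Also $a^\perp=(-a_2,a_1)$, and $\|\cdot\|$ is the $L_2$ norm.

A field is \emph{solenoidal} if its distributional divergence in $\Omega$ vanishes. A solenoidal field $v\in L_2$ has a normal trace $v_2|_{z=0}$ of mean zero. It is \emph{tangent} if this trace vanishes.

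We describe solutions by bi-Lipschitz maps $\Phi(t):\Omega\to\Omega$ taking $\{\pm z>0\}$ to $\Omega_\pm(t)$. A solution of \eqref{NS} on $[0,T_*]$ has a bounded solenoidal velocity with
\[
u-u_0\in C([0,T_*];L_2),\quad \nabla u\in L_2(0,T_*;L_2),\quad D_tu\in L_{2,\rm loc}((0,T_*];L_2),
\]
where $D_t=\pd_t+u\cdot\nabla$. Its interface is analytic and moves with normal velocity $u\cdot\Bn$. For a.e.\ $t$ and all solenoidal $\psi\in C_0^\infty(\Omega)^2$ it satisfies
\begin{equation}\label{weak}
\int_\Omega\rho(D_tu+\gamma_ae_2)\cdot\psi+\nu\mu\BD(u):\nabla\psi=\sigma\int_{\Gamma(t)}\kappa\,\psi\cdot\Bn .
\end{equation}
Solutions of \eqref{E} are Lipschitz on each side and satisfy \eqref{weak} with $\nu=0$.

\subsection{Main results}
Fix $\sigma_0>0$. We assume that $\Gamma_0$ is real analytic and that $u_0$ is solenoidal. We also assume that, for some horizontal constant vectors $\bar u_\pm$ and some $C_0$,
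\begin{equation}\label{data}
\|\pd^\gamma(u_0-\bar u_\pm)\|_{L_2(\Omega_\pm(0))}\le C_0^{|\gamma|+1}\gamma!\quad\text{for all multi-indices }\gamma.
\end{equation}
The curve need not be a graph. The tangential velocity may jump, and vorticity is allowed on both sides.

\begin{thm}\label{thm:E}
There is $T_E>0$ such that, for every $\sigma\in[0,\sigma_0]$, system \eqref{E} has a solution $(u^E,\Phi^E)$ on $[0,T_E]$ with the data $(u_0,\Gamma_0)$ and with an analytic interface.
\end{thm}

\begin{thm}\label{thm:main}
There are $T_*\in(0,T_E]$ and $r,C>0$ with the following property. For every $\nu\in(0,1]$ and $\sigma\in[0,\sigma_0]$, system \eqref{NS} has a solution $(u^\nu,\Phi^\nu)$ on $[0,T_*]$ with the data $(u_0,\Gamma_0)$, and the following assertions hold for $0\le t\le T_*$.
\begin{enumerate}[$(1)$]
\item $\|u^\nu(t)\|_{L_\infty}\le C$ and $\nu\int_0^{T_*}\|\nabla u^\nu\|^2\,dt\le C\nu^{1/2}$.
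\item The maps $\Phi^\nu(t,\cdot,0)$ and $\Phi^E(t,\cdot,0)$ parametrize the interfaces at constant speed. They are holomorphic in $|\Im x|<r$ and differ there by at most $C\nu^{1/4}$.
\item We have
\begin{gather*}
\|u^\nu\circ\Phi^\nu-u^E\circ\Phi^E\|+\|u^\nu-u^E\|_{L_2(\Omega^\nu_\pm(t)\cap\Omega^E_\pm(t))}\le C\nu^{1/4},\\
\|u^\nu-u^E\|_{L_2(\Omega)}\le C\nu^{1/8}.
\end{gather*}
\item If $\jmp{u^E}$ is not identically zero on $[0,T_*]$, there is $c>0$ such that for small $\nu$
\[
\sup_{t\le T_*}\|u^\nu\circ\Phi^\nu-u^E\circ\Phi^E\|\ge c\nu^{1/4},\qquad
\nu\int_0^{T_*}\|\nabla u^\nu\|^2\,dt\ge c\nu^{1/2}.
\]
\end{enumerate}
\end{thm}

\begin{rmk}
\begin{enumerate}[$(1)$]
\item Keep the fluids fixed, and multiply lengths by $\Lambda\gg1$ and velocities by $\Lambda^{1/2}$. Rescaling gives \eqref{NS} with $\nu=\Lambda^{-3/2}$ and surface tension $\sigma\Lambda^{-2}$. Since the theorem is uniform in $\sigma$, it also covers the nonlinear form of the low frequency regime of \cite{Sa}.
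\item The proof uses two dimensions essentially, and we do not treat higher dimensions. We prove uniqueness of $u^\nu$ only within the ball used in Section $8$. We do not claim that the rate in $(2)$, or the rate $\nu^{1/8}$, is optimal.
\end{enumerate}
\end{rmk}

\section{Reduction to a fixed domain}

This section derives the system that we solve. From now on the physical time is called $t'$.

Fix an orientation preserving diffeomorphism $\Phi_0$ of $\Omega$ which is the identity for large $|z|$, is smooth in $z$, and is holomorphic in $x$ in a strip. We require that $\Phi_0(\cdot,0)$ parametrize $\Gamma_0$ at constant speed. To obtain $\Phi_0$, take a smooth such map given by isotopy extension. Then mollify it in $x$ with the heat kernel, and restore its trace with a cut-off function of $z$. These changes are small in $C^1$.

For a map $\Phi$, let $F=\nabla\Phi$ have the columns $F_1=\pd_x\Phi$ and $F_2=\pd_z\Phi$. Put
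\[
J=\det F,\quad P=F/J,\quad G=F^\tr F/J,\quad \vartheta=\arg F_1,\quad U=u\circ\Phi=PV .
\]
Then $\det G=1$, and $u$ is solenoidal exactly when $V$ is. The subscript $0$ refers to the initial values. We move $\Phi$ by
\begin{equation}\label{mesh}
\pd_{t'}\Phi=\sfv(F,V):=\beta F_1+\xi F_1^\perp,\qquad \xi=\frac{V_2}{|F_1|^2},\quad\beta=\pd_x^{-1}(\xi\pd_x\vartheta).
\end{equation}
Since $U\cdot F_1^\perp=V_2$, we have $U-\sfv=cF_1$ with $c=U\cdot F_1/|F_1|^2-\beta$. Thus the lines $z=\mathrm{const}$ are material, and $D_t$ becomes $\pd_{t'}+c\pd_x$. Differentiating \eqref{mesh} in $x$ gives
\begin{equation}\label{angle}
\begin{aligned}
(\pd_{t'}-\beta\pd_x)\log|F_1|&=-\av(\xi\pd_x\vartheta),\\
(\pd_{t'}-\beta\pd_x)\vartheta&=\pd_x\xi+\xi\pd_x\log|F_1|.
\end{aligned}
\end{equation}
Hence $|F_1|$ equals a function $L(t')$ on $z=0$, and $\kappa=\pd_x\vartheta/L$.

The field $\sfv$ depends only on $F_1$ and $V_2$. Moreover $\pd_zF_1=\pd_xF_2$ and $\pd_zV_2=-\pd_xV_1$. We use these relations to write $\nabla\sfv$ as an expression $K(F,V)$ \emph{containing no $z$-derivative}. Define also
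\[
Q(F,V)=F^\tr\big(P'(F)[K]\,V+c\,\pd_x(PV)\big)+\gamma_a(F^\tr-I)e_2 .
\]
We give order $0$ to $V$ and to analytic functions of $F$. A sum or product has the larger of the two orders. The operator $\pd_x$ raises the order by one, and $\pd_x^{-1}$ lowers a positive order by one. Then $K$ and $Q$ have order one, and orders above two never occur in their construction. In a scale of algebras they therefore cost one $x$-derivative. The expression $K$ is linear in $V$. Apart from the gravity term, $Q$ is a sum of products of two expressions that are linear in $V$ and of order at most one.

For a small $T>0$, we introduce a new time $t$ and new quantities by
\[
dt'=TL^{3/2}dt,\qquad \ep^2=T\nu,\qquad\varsigma=T\sqrt\sigma,\qquad\Theta=\sqrt{\sigma L}\,\vartheta|_{z=0}.
\]
Set $\alpha=\alpha(F)=(\av|F_1|^2)^{3/4}|_{z=0}$, which equals $L^{3/2}$. Set also
\begin{gather*}
S(F,V,\Theta)=\alpha\big(\beta\pd_x\Theta-\tfrac12\av(\xi\pd_x\vartheta)\Theta\big)\big|_{z=0},\\
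\langle\CA_FV,\phi\rangle=\int_{\dot\Omega}\mu\,\Sigma_F[\nabla(PV)]:\nabla(P\phi),\qquad
\Sigma_F[X]=J(XF^{-1}+F^{-\tr}X^\tr)F^{-\tr}.
\end{gather*}
We put $\psi\circ\Phi=P\phi$ in \eqref{weak} and use $\int\rho\phi_2=0$. This gives
\begin{equation}\label{red}
\left\{\begin{aligned}
&\pd_tF=T\alpha K(F,V),\qquad \pd_t\Theta=\varsigma\pd_xV_2|_{z=0}+TS(F,V,\Theta),\\
&\big\langle\rho G\pd_tV+T\alpha\rho Q(F,V)+\ep^2\alpha\CA_FV,\phi\big\rangle=\varsigma\int_\BT\pd_x\Theta\,\phi_2|_{z=0}
\end{aligned}\right.
\end{equation}
for all solenoidal $\phi\in H^1(\Omega)$.

We treat $\Theta$ as an independent unknown. Suppose that $(F,V,\Theta)$ solves \eqref{red} with the correct initial values, that $V$ is solenoidal, and that $F$ is curl free and uniformly close to $F_0$. Then $\Phi=\Phi_0+T\int_0^t\alpha\sfv$ has gradient $F$ and is bi-Lipschitz. By uniqueness for the linear transport equations \eqref{angle}, we have $|F_1|=L$ and $\Theta=\sqrt{\sigma L}\,\vartheta$ on $z=0$. So we recover a solution of \eqref{weak}.

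\section{Function spaces}

This section collects the product estimates. Fix
\[
\theta=5/8,\qquad s=3,\qquad \ell=1+r|k|,\qquad\lambda=|\omega|+\ell ,
\]
where $\omega$ is the variable dual to $t$. The number $r$ is small and depends only on the data. It is chosen in Section 7, and $T$ is chosen after it. Constants in $\lesssim$ may depend on $r$, but not on $T$, $\ep$ or $\sigma\le\sigma_0$.

For $u(t,x)$ vanishing for $t<0$, put
\[
u^\sharp=e^{(3-t)\ell(D)}u,\qquad\|u\|_{a,b}=\|\lambda^a\ell^b\widehat{u^\sharp}\|,
\]
where the Fourier transform is taken in $(t,x)$. Let $H^{a,b}$ be the space of restrictions of such functions to $t<1$, with the quotient norm. All the spaces below are formed by restriction in the same way. Estimates are proved for representatives on the line, multiplied by a function $\chi\in C_0^\infty(-1,2)$ equal to $1$ near $[0,1]$. Since $(\pd_tu)^\sharp=(\pd_t+\ell)u^\sharp$, the derivative $\pd_t$ is an isomorphism $H^{a+1,b}\to H^{a,b}$.

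Write $L_pH^{a,b}=L_p(\BR_z;H^{a,b})$. Gradients are taken in $\dot\Omega$, so elements of the following spaces may jump at $z=0$:
\begin{align*}
\|u\|_{\CX^b}&=\|u\|_{L_2H^{\theta,b+1/2}}+\ep\|\nabla u\|_{L_2H^{\theta,b}},\\
\|u\|_{\CV^b}&=\|u\|_{L_2H^{\theta+1/2,b}}+\ep\|\nabla u\|_{L_2H^{\theta,b}},\\
\|u\|_{\CW}&=\|u\|_{L_2H^{\theta+1,s-1/2}}+\ep\|\nabla u\|_{L_2H^{\theta+1,s-1}}.
\end{align*}
Here $1\le b\le s$. We have $\CW\subset\CV^s\subset\CX^s$, and $\int_0^t$ maps $\CX^{s-1}$ to $\CW$. Put $\CZ^b=L_2H^{\theta-1/2,b}$ for $1\le b\le s+1/4$. Let $\CX'$ be the space of functionals
\begin{equation}\label{func}
H^1(\dot\Omega)\ni\phi\mapsto\int_{\dot\Omega}n_0\cdot\phi+\ep n_1:\nabla\phi,\qquad n_0\in L_2H^{\theta,s-1/2},\quad n_1\in L_2H^{\theta,s}.
\end{equation}
The forcing space is $\CY=\CX'+\CZ^{s+1/4}$.

We write $g=O_p(M)$ if $g$ is holomorphic in $|\Im x|<r_0$ and
\[
\|(t\pd_t)^jg(t,x,\cdot)\|_{L_p(\BR)}\le C_jM\qquad(0<t\le2,\ |\Im x|<r_0,\ j\ge0).
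\]
For functions independent of $z$ we write $O(M)$. The width $r_0$ depends only on the data. It is decreased finitely many times before $r\ll r_0$ is chosen, so $x$-derivatives preserve this notation.

\begin{lem}\label{lem:prod}
Let $b\ge1$. Then
\begin{align*}
\|uv\|_{a,b}&\lesssim\|u\|_{\theta,b}\|v\|_{a,b}&&(0\le a\le\theta),\\
\|uv\|_{a,b}&\lesssim\|u\|_{a,b}\|v\|_{\theta,b}+\|u\|_{\theta,b}\|v\|_{a,b}&&(\theta\le a\le2).
\end{align*}
Suppose that we retain only a set of interactions in which the $x$-frequency of $u$ is at least that of $v$ in modulus. Then $b$ may be replaced by $1$ in the norms of $v$.
\end{lem}

\begin{proof}
The $k$th mode of $(\chi uv)^\sharp$ is
\[
\sum_{k_1+k_2=k}\chi e^{-(3-t)\Delta}u^\sharp_{k_1}v^\sharp_{k_2},\qquad\Delta=\ell_1+\ell_2-\ell\ge0 ,
\]
where the subscripts $1,2$ refer to the frequencies of $u$ and $v$. The Fourier transform of $\chi e^{-(3-t)\Delta}$ is $O((1+|\omega|)^{-4})$, uniformly in $\Delta$. It therefore suffices to estimate the convolution of $|\widehat{u^\sharp}|$ and $|\widehat{v^\sharp}|$.

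We have $\ell^b\lesssim\ell_1^b$ when $\ell_2\le\ell_1$, and symmetrically. We also have $\lambda^a\lesssim\lambda_1^a+\lambda_2^a$. For $a\le\theta$, this gives $\lambda^a\lesssim\lambda_1^\theta\lambda_2^a(\lambda_1^{-\theta}+\lambda_2^{-\theta})$. Now $\ell^{-1}$ is square summable and $(1+|\omega|)^{-\theta}$ is square integrable. Young's inequality in $\omega$ and then in $k$ gives the result.
\end{proof}

\begin{lem}\label{lem:hardy}
Let $0\le c\le a\le2$ and $0\le b\le s+1$. Multiplication by $t^{-c}g$ has norm $\lesssim M$ in each of the following cases:
\begin{itemize}
\item from $L_2H^{a,b}$ to $L_2H^{a-c,b}$, if $g=O_\infty(M)$;
\item from $H^{a,b}$ to $L_2H^{a-c,b}$, if $g=O_2(M)$;
\item from $H^{a,b}$ to $H^{a-c,b}$, if $g=O(M)$.
\end{itemize}
In particular, $t^{c'}O_2(M)$ has norm $\lesssim M$ in $L_2H^{a,b}$ whenever $c'>a-1/2$.
\end{lem}

\begin{proof}
Let $h^a$ consist of the functions in $H^a(\BR)$ supported in $[0,\infty)$. By Hardy's inequality, a scalar or Hilbert valued $g(t)$ with $(t\pd_t)^jg$ bounded for $j\le2$ is a multiplier on $h^0$ and on $h^2$. Also $t^{-2}$ maps $h^2$ to $h^0$. Complex interpolation, using the multipliers $t^{iy}$, shows that $t^{-c}g$ maps $h^a$ to $h^{a-c}$. By scaling in $t$, the bound is uniform for the norms with weight $(|\omega|+\ell)^a$.

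We apply this to the $j$th Fourier coefficient of $g$ in $x$, which is $O(Me^{-r_0|j|})$. Conjugation adds the factor $\chi e^{(3-t)(\ell(k+j)-\ell(k))}$, of size at most $Ce^{Cr|j|}$. The change of weights costs a power of $1+|j|$. Summation in $j$ proves the bounds. The last assertion follows because $1_{t>0}\chi t^{c'}\in h^a$.
\end{proof}

Write $\tn g\le M$ if $g=g_1+g_2$, where $g_1,\ep\nabla g_1=O_\infty(M)$ and $\|g_2\|_\CW\le M\ep^{1/2}$.

\begin{lem}\label{lem:alg}
\begin{enumerate}[$(1)$]
\item If $E$ is $\CW$, $\CV^b$ or $\CX^b$, then $\|uv\|_E\lesssim\ep^{-1/2}\|u\|_E\|v\|_E$.
\item If $\tn g\le M$, multiplication by $g$ has norm $\lesssim M$ on these spaces, on $\CZ^b$ and on $\CX'$. The commutator $[\HH,g]$ maps $\CV^1$ to $\CV^s$ and $\CZ^1$ to $\CZ^{s+1/4}$, with norm $\lesssim M$.
\item If $g,\ep\sqrt t\,\nabla g=O_\infty(M)$, multiplication by $g$ has norm $\lesssim M$ on $\CV^b$.
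\end{enumerate}
\end{lem}

\begin{proof}
The Sobolev inequality on each half line, and duality, give
\begin{equation}\label{sob}
\begin{gathered}
\|u\|_{L_\infty H^{\theta,b+1/4}}\lesssim\ep^{-1/2}\|u\|_{\CX^b},\qquad
\|u\|_{L_\infty H^{\theta+1,s-1}}\lesssim\ep^{-1/2}\|u\|_\CW,\\
\|u\|_{\CX'}\lesssim\ep^{-1/2}\|u\|_{L_1H^{\theta,s}}.
\end{gathered}
\end{equation}
For (1), apply Lemma \ref{lem:prod} at each $z$ and measure one factor in $L_\infty$. In the gradient norms, this is the undifferentiated factor. In the remaining norm of $\CV^b$, it is the factor with time index $\theta$. In the remaining norms of $\CX^b$ and $\CW$, it is the factor of lower $x$-frequency.

For (2), we treat $g_1$ by Lemma \ref{lem:hardy}, and $g_2$ by Lemma \ref{lem:prod} and \eqref{sob}. On $\CX'$ the only additional term is $\ep n_1\nabla g_2\in L_1H^{\theta,s}$. The commutator retains only interactions with $\operatorname{sgn}(k_1+k_2)\ne\operatorname{sgn}k_2$, and these satisfy $|k_1|\ge|k_2|$. So the last part of Lemma \ref{lem:prod} applies to $g_2$, and the exponential decay of Fourier coefficients handles $g_1$.

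Assertion (3) follows from Lemma \ref{lem:hardy} with $c=0$ and $c=1/2$.
\end{proof}

Let $g$ be analytic near the range of $F_0$. Suppose that $\bar F-F_0$ and $\ep\nabla(\bar F-F_0)$ are $O_\infty(T)$. Taylor expansion at $\bar F$ and Lemma \ref{lem:alg} give
\begin{equation}\label{comp}
\|g(\bar F+\wt F)-g(\bar F)\|_E\lesssim\|\wt F\|_E\qquad(E=\CW,\ \CV^b),
\end{equation}
provided that $T$ and $\ep^{-1/2}\|\wt F\|_E$ are small.

For the Euler equations we use the spaces
\[
\sfH^b_\varrho=\{u:\ e^{\varrho|D|}(1+|D|)^bu\in H^3(\dot\Omega)\},\qquad b\ge1,\quad 0<\varrho\le\varrho_0 .
\]
By the same argument in $k$, they are algebras uniformly in $\varrho$. Moreover $[\HH,g]$ maps $\sfH^1_\varrho$ to $\sfH^3_\varrho$ for $g\in\sfH^3_\varrho$.

\section{Analysis of boundary operators}

This section studies potential flows in the coordinates of Section 3. Let $\QQ$ be the orthogonal projection of $L_2$ onto the tangent fields. For $f$ of mean zero, put $\CP f=\mp\nabla|D|^{-1}e^{-|z||D|}f$ in $\pm z>0$. This field is solenoidal and has normal trace $f$.

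Let $G$ be symmetric, possibly complex, and close to $G_0$. Let $\QQ_Gm$ be the tangent field $w$ with $\QQ(Gw-m)=0$. With transposes taken for the bilinear pairing, define
\begin{gather*}
\CP_G=(I-\QQ_GG)\CP,\qquad\CN_G^\pm=\CP_G^\tr1_\pm G\CP_G=:|D|^{-1}+\CR_G^\pm,\\
\CN_G=\CN^+_G+\CN^-_G,\qquad\CM_G=\rho_+\CN_G^++\rho_-\CN_G^- .
\end{gather*}
The field $\CP_Gf$ is solenoidal with normal trace $f$. On each side, $G\CP_Gf$ is the gradient of a function with trace $\mp\CN_G^\pm f$. In particular,
\begin{equation}\label{jump}
\jmp{(G\CP_Gf)_1}=-\pd_x\CN_Gf .
\end{equation}
Let $v=w+\CP_Gf$ and $\phi=\phi'+\CP_Gg$, with $w$ and $\phi'$ tangent. The field $\rho G\CP_Gf$ annihilates tangent fields at every time. Differentiating this fact in $t$ gives
\begin{equation}\label{mass}
\int_\Omega\rho G\pd_tv\cdot\phi=\int_\Omega\rho\big(G\pd_tw-(\pd_tG)\CP_Gf\big)\cdot\phi'+\int_\BT g\,\CM_G\pd_tf .
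\end{equation}

\begin{lem}\label{lem:id}
If $\det G=1$, then
\begin{equation}\label{key}
\pd_x\CR_G^\pm=(|D|^{-1}+\CN_G^\pm)^{-1}\,\CP_G^\tr1_\pm[\HH,G]\,\CP_G .
\end{equation}
\end{lem}

\begin{proof}
We work on one side. Put $v=\CP_Gf$ and $\mathcal H=\mp\pd_x\CN_G^\pm$, so that $(Gv)_1=\mathcal Hf$ on $z=0$. The field $v'=(Gv)^\perp$ is divergence free and has normal trace $\mathcal Hf$. Since $G$ is symmetric with determinant one, $Gv'=v^\perp$, and this is a gradient. Hence $v'=\CP_G\mathcal Hf$ on this side. It follows that $\mathcal H^2f=(v^\perp)_1|_{z=0}=-f$.

Thus both $\pd_x\CN^\pm_G$ and $\HH=\pd_x|D|^{-1}$ have square $-I$. Consequently
\[
(\HH+\pd_x\CN^\pm_G)(\pd_x\CN^\pm_G-\HH)=\pd_x[\HH,\CN_G^\pm],
\]
that is, $(|D|^{-1}+\CN_G^\pm)\pd_x\CR_G^\pm=[\HH,\CN_G^\pm]$.

Now $\CN_G^\pm=\CP^\tr1_\pm(G-G\QQ_GG)\CP$. The operator $\HH$ commutes with $\CP$, $\CP^\tr$ and $\QQ$, so $[\HH,\QQ_G]=-\QQ_G[\HH,G]\QQ_G$. Therefore $[\HH,\CN_G^\pm]=\CP_G^\tr1_\pm[\HH,G]\CP_G$. The inverse in \eqref{key} exists at $G_0$ by positivity, and near $G_0$ by a Neumann series.
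\end{proof}

Call a time independent operator $A$ between translation invariant Hilbert spaces \emph{regular} if $A=\sum_jA_j$, where $A_j$ shifts the mode $k$ to $k+j$ and $\|A_j\|\le Ce^{-c|j|}$. Equivalently, the conjugate of $A$ by a translation in $x$ depends analytically on the translation. Products, transposes and inverses of regular operators are regular.

Say that a weight $m(\omega,k)$ is \emph{temperate} if a shift by $(\omega',j)$ changes it by at most a factor $C(1+|\omega'|+|j|)^C$. By the summation used in Lemma \ref{lem:hardy}, a regular operator remains bounded after inserting a temperate weight and the factor $e^{(3-t)\ell}$ or $e^{\varrho|k|}$, if $r,\varrho\ll c$.

For a space $E$ of fields, put $E_n=\{f:\CP f\in E\}$ and $E_d=|D|^{-1}E_n$.

\begin{lem}\label{lem:op}
Let $\det G=1$.
\begin{enumerate}[$(1)$]
\item Suppose that $\eta=\tn{G-G_0}$ is small. Then $\QQ_G$ is bounded on $\CX'$ and on $E=\CV^b,\CX^b,\CZ^b$. The following operators are bounded:
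\begin{gather*}
\CP_G:E_n\to E,\qquad\CP_G^\tr:E\to E_d,\qquad\CM_G^{-1}:E_d\to E_n,\\
\CR_G^\pm:(\CV^1)_n\to(\CV^s)_d,\qquad\CR_G^\pm:(\CZ^1)_n\to(\CZ^{s+1/4})_d .
\end{gather*}
They depend holomorphically on $G$ and differ from their values at $G_0$ by $\lesssim\eta$.
\item If $\eta=\|G-G_0\|_{\sfH^3_\varrho}$ is small, the same holds with $E=\sfH^b_\varrho$, $1\le b\le3$. In this case $\CR^\pm_G$ maps $(\sfH^1_\varrho)_n$ to $(\sfH^3_\varrho)_d$.
\item $\CR^\pm_{G_0}$ is regular from $H^{-m}(\BT)$ to $H^m(\BT)$ for every $m$.
\end{enumerate}
\end{lem}

\begin{proof}
By the Lax--Milgram lemma and regularity for the Neumann problem, $\QQ G_0$ is an isomorphism of the tangent fields in $H^m(\dot\Omega)$ for each $m\ge0$. Hence $\QQ_{G_0}$ is regular on these spaces. By symmetry it is also regular on the dual of $H^1(\dot\Omega)$. The operators $\CN^\pm_{G_0}:H^{-1/2}\to H^{1/2}$ are regular and coercive on functions of mean zero. So $\CM_{G_0}$ and $|D|^{-1}+\CN^\pm_{G_0}$ have regular inverses.

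The explicit formula for $\CP$ shows that $\CP^\tr1_\pm$ maps $E$ to $E_d$. We expand $\QQ_G=(I+\QQ_{G_0}(G-G_0))^{-1}\QQ_{G_0}$, and then the other inverses, in Neumann series. These converge by the multiplier bounds of Section 4. Finally, \eqref{key} and the commutator bounds give the assertions on $\CR_G^\pm$. For (3), note that the $j$th piece of $[\HH,G_0]$ acts only on the modes $|k|\le|j|$.
\end{proof}

\section{The Euler solution and an approximate solution}

\subsection{Proof of Theorem \ref{thm:E}}
Take $T=1$ and $\ep=0$ in \eqref{red}. Write $V=\bar u+w+\CP_Gf$, where $\bar u=1_+\bar u_++1_-\bar u_-$ and $w$ is tangent. By \eqref{mass}, it suffices to solve
\begin{equation}\label{euler}
\begin{aligned}
\pd_tF&=\alpha K,&\pd_tw&=\alpha\QQ_G\big(G'(F)[K]\,\CP_Gf-Q\big),\\
\pd_t\Theta&=\sqrt\sigma\,\pd_xf+S,\quad&\pd_tf&=\CM_G^{-1}\big(\sqrt\sigma\,\pd_x\Theta-\alpha\CP_G^\tr\rho Q\big).
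\end{aligned}
\end{equation}
Let $B_\varrho^b$ be the space of $(F-F_0,w,f,\Theta)$ such that $F-F_0\in\sfH^b_\varrho$ is curl free, $w\in\sfH^b_\varrho$ is tangent, and
\[
e^{\varrho|D|}(f,\Theta)\in H^{b+5/2}(\BT)\times H^{b+3}(\BT).
\]
The condition on $f$ means $f\in(\sfH^b_\varrho)_n$. By \eqref{data} and Taylor expansion of $u_0$, the initial datum lies in $B^3_{2\varrho_0}$ for small $\varrho_0$.

The linear system
\[
\pd_t\Theta=\sqrt\sigma\,\pd_xf,\qquad(\rho_++\rho_-)\pd_tf=\sqrt\sigma\,|D|\pd_x\Theta
\]
conserves $|\Theta_k|^2+(\rho_++\rho_-)|k|^{-1}|f_k|^2$. It therefore generates a group of isometries of every $B^b_\varrho$, suitably normed. We claim that the rest of \eqref{euler} is a bounded holomorphic map from a ball about the datum in $B_\varrho^3$ into $B^2_\varrho$, uniformly in $\varrho$ and $\sigma$. The terms containing $K$, $Q$ and $S$ have order one. The remaining term is
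\[
\sqrt\sigma(\CM_G^{-1}-\CM_I^{-1})\pd_x\Theta=-\sqrt\sigma\,\CM_G^{-1}(\rho_+\CR_G^++\rho_-\CR^-_G)\CM_I^{-1}\pd_x\Theta ,
\]
and it is covered by Lemma \ref{lem:op} (2). This proves the claim.

After conjugation by the group, we have an equation $y'=\mathcal F(t,y)$. The map $\mathcal F$ is continuous in $t$. From a fixed ball of $B^3_\varrho$ to $B^3_{\varrho'}$, $\varrho'<\varrho$, it is bounded and Lipschitz with constants $C/(\varrho-\varrho')$. Under these hypotheses, Nishida's theorem \cite{Ni} gives a solution in $B^3_{\varrho_0/2}$ for a time depending only on $C$, $\varrho_0$ and the ball. By the equations, all its time derivatives are bounded in $B^3_{\varrho_0/4}$. This proves Theorem \ref{thm:E}. \qed

\subsection{The approximate solution}
Let $(F^E,V^E,\Theta^E)$ be this solution evaluated at time $Tt$, $0\le t\le2$. It solves \eqref{red} with $\ep=0$. Put $\delta=\ep\sqrt t$, and let $\mathcal E(F,V)$ denote the functional on the left of the last equation in \eqref{red}.

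\begin{prp}\label{prp:app}
There are a solenoidal field $V^a$ and curl free fields $F^\star,F^a$, all continuous across $z=0$ for $t>0$ and with initial values $V_0,F_0,F_0$, such that
\[
\pd_tF^a=T\alpha(F^E)K(F^\star,V^a)
\]
and the following assertions hold.
\begin{enumerate}[$(1)$]
\item For $l\le2$,
\[
(\delta\pd_z)^lV^a=O_\infty(1),\qquad(\delta\pd_z)^l(V^a-V^E)=t^{1/4}O_2(\ep^{1/2}).
\]
\item For $\bar F=F^\star$ and $\bar F=F^a$,
\[
(\delta\pd_z)^l(\bar F-F_0)=tO_\infty(T)\ \ (l\le1),\qquad(\delta\pd_z)^l(\bar F-F^E)=t^{5/4}O_2(T\ep^{1/2})\ \ (l\le2).
\]
\item On $z=0$, we have $V_2^a-V_2^E=t^{1/2}O(\ep)$ and $F_1^a-F_1^E=t^{3/2}O(\ep)$.
\item There is $n^a$ with $\|n^a\|_\CY\lesssim\ep^{1/2}$ such that, for all solenoidal $\phi\in H^1(\Omega)$,
\[
\langle\mathcal E(F^a,V^a),\phi\rangle-\varsigma\int_\BT\pd_x\Theta^E\phi_2|_{z=0}=\langle n^a,\phi\rangle .
\]
\end{enumerate}
\end{prp}

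\begin{proof}
Write $g\in\BL$ if $|(t\pd_t)^j(\delta\pd_z)^lg|\le C_{jl}e^{-c|z|/\delta}$ in the strip, for all $j,l$. Then $g=t^{1/4}O_2(\ep^{1/2})$.

{\bf Step 1.} We construct the velocity. Put
\[
m_\pm=\sqrt{\rho_\pm\mu_\pm},\qquad d_\pm(x)=\alpha_0\frac{\mu_\pm}{\rho_\pm}\,|F_0^{-\tr}e_2|^2\big|_{z=0},
\]
and define
\[
B=\mp\frac{m_\mp}{m_++m_-}\jmp{V_1^E}\operatorname{erfc}\Big(\frac{|z|}{2\delta\sqrt{d_\pm}}\Big),\qquad\Psi=\int_{\pm\infty}^zB\,dz'\qquad(\pm z>0).
\]
Then $B\in\BL$, and
\begin{equation}\label{layer}
\jmp B=-\jmp{V_1^E},\qquad\jmp{\mu\pd_zB}=0,\qquad\pd_tB-\ep^2d_\pm\pd_z^2B\in\BL .
\end{equation}
The field $(B,-\pd_x\Psi)$ is divergence free on each side. Its normal jump is $\delta g$, where $g$ has mean zero and is smooth in $t$. Let
\[
f_-=\rho_+\CM_{G_0}^{-1}\CN^+_{G_0}g,\qquad f_+=f_--g,\qquad V^1=1_+\CP_{G_0}f_++1_-\CP_{G_0}f_- .
\]
Then $\jmp{V_2^1}=-g$, and $\rho G_0V^1$ annihilates all solenoidal fields. Put $\Psi^1=-\delta\jmp{V_1^1}1_+ze^{-z/\delta}$ and
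\[
V^a=V^E+(B,-\pd_x\Psi)+\delta V^1+(\pd_z\Psi^1,-\pd_x\Psi^1).
\]
This field is continuous and solenoidal. It has the form $V^E+Be_1+\delta V^1+\delta R$ with $R\in\BL$. This gives (1) and the first part of (3).

{\bf Step 2.} We construct the geometry. Let
\[
F^\star=F^E-\nabla\big(\jmp{F_2^E}1_+ze^{-z/\delta}\big),
\]
and define $F^a$ by the stated equation. Since $\jmp{F_2^E}=tO(T)$, we have $F^\star-F^E\in Tt\,\BL$. This gives (2) for $F^\star$. Since $K$ contains no $z$-derivative, $K(F^\star,V^a)$ obeys the bounds (1), with $K(F^E,V^E)$ in place of $V^E$. Integration in $t$ gives (2) for $F^a$. On $z=0$ we have $F_1^\star=F_1^E$, and $\sfv$ depends only on $F_1$ and $V_2$. This gives the second part of (3).

{\bf Step 3.} We estimate the residual. Write $\approx$ for equality modulo $t^{-1/4}O_2(\ep^{1/2})$. By Lemma \ref{lem:hardy}, such errors are $\lesssim\ep^{1/2}$ in $\CZ^{s+1/4}$. We subtract the Euler equation. By (1)--(3), the difference of the terms containing $Q$ is $\approx0$.

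Both $\pd_tB$ and $\ep^2\pd_z^2B$ lie in $t^{-1}\BL$, and $F^a-F_0|_{z=0}=tO_\infty(1)+zO_\infty(1)$. So their coefficients may be frozen at $t=z=0$. In particular,
\[
\rho G(F^a)\pd_tV^a-\rho G(F^E)\pd_tV^E\approx\rho\,\pd_tB\,G_0|_{z=0}e_1+\frac\ep{2\sqrt t}\rho G_0V^1 .
\]
The last term annihilates $\phi$.

In the viscous term we integrate by parts on each side. By (1), (2) and the form of $V^a$, every bulk term is $\approx0$ except the one containing $\pd_z^2B$. The vector $F_0^{-\tr}e_2$ is orthogonal to $F_0e_1$, so that term is
\[
\approx-\rho\,\ep^2d_\pm\pd_z^2B\,G_0|_{z=0}e_1 .
\]
By \eqref{layer}, the sum of the bulk terms is $\approx0$.

On $z=0$ the terms containing $\pd_zB$ cancel, because $F^a$ is continuous and $\jmp{\mu\pd_zB}=0$. What remains is $\int_\BT j\cdot\phi$ with $j=O(\ep)$. We write it as $-\int_{z>0}j\cdot\pd_z(e^{-z/\delta}\phi)$. This has the form \eqref{func} with $n_0\approx0$ and $n_1=t^{1/4}O_2(\ep^{1/2})$. Lemma \ref{lem:hardy} bounds $n_1$ in $L_2H^{\theta,s}$, since $1/4>\theta-1/2$. This proves (4).
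\end{proof}

\section{Uniform estimates for the linear problem}

This section solves the linear problem for $\Bu=(w,f,\tau,\Theta)$. Here $w$ is tangent, $f$ has mean zero, and $v=w+\CP_Gf$. The function $\tau$ on $\BT$ is the multiplier for the continuity of $v$. In view of \eqref{jump} and \eqref{mass}, define
\begin{equation}\label{L}
\CL_F\Bu=\begin{pmatrix}
\phi\mapsto\langle\rho G\pd_tw+\ep^2\alpha\CA_Fv,\phi\rangle+\int_\BT\tau\jmp{(G\phi)_1}\quad(\phi\text{ tangent})\\[2pt]
\CM_G\pd_tf+\ep^2\alpha\CP_G^\tr\CA_Fv+\CN_G\pd_x\tau-\varsigma\pd_x\Theta\\[2pt]
-\jmp{(Gw)_1}+\pd_x\CN_Gf\\[2pt]
\pd_t\Theta-\varsigma\pd_xf
\end{pmatrix}.
\end{equation}
The third row equals $-\jmp{(Gv)_1}$. Introduce the weights
\[
\sfb=\ep\lambda^{1/2}+\ep^2|k|,\qquad\sfd=\sfb+(\ell+\lambda\ell^{-1/2})/|k| .
\]
The weight $\sfb$ is the size of the coefficient $D_+D_-/(D_++D_-)$ in the boundary symbol of \cite[Lemma 3.5]{Sa}. For fixed $\omega$, let $\BE_\omega$ be the Hilbert space with norm
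\[
\|\Bu\|_\omega^2=\|\lambda^{1/2}w\|^2+\ep^2\|\nabla w\|^2+\|\sfd^{1/2}f\|^2+\|\sfb^{-1/2}\tau\|^2+\|\ell^{1/2}\Theta\|^2 .
\]
Let $\BE$ be the space-time space with squared norm $\int\|\lambda^\theta\ell^s\widehat{\Bu^\sharp}\|_\omega^2\,d\omega$. Let $\BE'$ be built in the same way on the dual of $\BE_\omega$. All these weights are temperate, uniformly in the parameters. For $\Bu\in\BE$ we have
\begin{equation}\label{incl}
w\in\CV^s,\qquad\CP f\in\CX^s\cap\CV^{s-1/4},\qquad f\in H^{\theta,s},\qquad\Theta\in H^{\theta,s+1/2}.
\end{equation}
We shall use the trace inequality, for each mode,
\begin{equation}\label{trace}
\sfb|w_k(0\pm)|^2\le2\big(\lambda^{1/2}\|w_k\|+\ep|k|\|w_k\|\big)\,\ep\|\pd_zw_k\| .
\end{equation}

\begin{prp}\label{prp:lin}
Let $r$ be sufficiently small and $\varsigma\le r^{3/2}$. Then $\CL_{F_0}$ has a real right inverse $\CS:\BE'\to\BE$, bounded uniformly in $\ep\le1$ and $\varsigma$.
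\end{prp}

\begin{proof}
In this proof the constants are independent of $r$. We write $\CP_0,\CM_0,\CN_0$ for the operators at $G_0$.

{\bf Step 1.} We introduce a model problem at fixed $\omega$. With $(\cdot,\cdot)$ the Hermitian product, put
\[
\mathfrak m(\Bu,\Bu')=(\rho G_0w,w')+(\CM_0f,f')+(\Theta,\Theta'),\qquad\mathfrak jv=\jmp{(G_0v)_1},
\]
and
\begin{align*}
\mathfrak l(\Bu,\Bu')={}&i\omega\,\mathfrak m(\Bu,\Bu')+\mathfrak m(\ell^{1/2}\Bu,\ell^{1/2}\Bu')+\ep^2\alpha_0\langle\CA_{F_0}v,\overline{v'}\rangle\\
&+(\tau,\mathfrak jv')-(\mathfrak jv,\tau')-\varsigma(\pd_x\Theta,f')-\varsigma(\pd_xf,\Theta').
\end{align*}
Let $\sfN=\|\Bu\|_\omega$, and let $\sfF$ be the dual norm of $\mathfrak l(\Bu,\cdot)$. We claim that $\sfN\le C\sfF$.

First take $\Bu'=\Bu$. The second line of $\mathfrak l$ is then purely imaginary. We use Korn's inequality in each of $\Omega_\pm(0)$, together with $\|f\|_{H^{1/2}}\le C\|v\|_{H^1(\dot\Omega)}$ and $\|\CP_0f\|_{H^1(\dot\Omega)}\le C\|f\|_{H^{1/2}}$. The real part gives
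\begin{equation}\label{e1}
\begin{aligned}
\sfe^2:={}&\|\ell^{1/2}w\|^2+\ep^2\|\nabla w\|^2+\|(\ell/|k|+\ep^2|k|)^{1/2}f\|^2+\|\ell^{1/2}\Theta\|^2\\
\le{}&C\sfF\sfN .
\end{aligned}
\end{equation}

Next let $j\in C^\infty(\BT)$ and $0<\eta<1$. Take $\Bu'=(w',0,0,0)$, where
\[
w'=(\pd_z\psi,-\pd_x\psi),\qquad\psi_k=j_k1_+ze^{-z\sfb/(\eta\ep^2)} .
\]
Then $\jmp{w_1'}=j$, and
\[
\|\lambda^{1/2}w'\|\le C\eta^{1/2}\|\sfb^{1/2}j\|,\qquad\ep\|\nabla w'\|\le C\eta^{-1/2}\|\sfb^{1/2}j\|.
\]
Here $\mathfrak jw'=(G_0)_{11}j$, and multiplication by $(G_0)_{11}^{\pm1}$ is regular. By duality,
\begin{equation}\label{e2}
\|\sfb^{-1/2}\tau\|\le C\eta^{1/2}\sfN+C_\eta(\sfF+\sfe).
\end{equation}

Now take $\Bu'=(w,\ell^{-1/2}f,0,0)$. We have $\varsigma|k|\ell^{-1/2}\le\ell|k|^{-1/2}$, so the capillary term is at most $C\sfe^2$. By \eqref{trace}, $\|\sfb^{1/2}\mathfrak jv'\|\le C\sfN$. Commuting $\ell^{1/4}$ with the regular operator $\CM_0$ produces a relative error $O(r)$. Hence
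\begin{equation}\label{e3}
|\omega|\big(\|w\|^2+\|\ell^{-1/4}|k|^{-1/2}f\|^2\big)\le C\big(\sfF\sfN+\sfe^2+\|\sfb^{-1/2}\tau\|\sfN\big).
\end{equation}

Finally,
\[
2\HH f=\jmp{(G_0w)_1}-\mathfrak jv-\pd_x(\CR^+_{G_0}+\CR^-_{G_0})f .
\]
Varying $\tau'$ shows that $\|\sfb^{1/2}\mathfrak jv\|\le\sfF$. We bound the first term by \eqref{trace}. By Lemma \ref{lem:op} (3), the $\sfb^{1/2}$-weighted norm of the last term is at most $C\|\lambda^{1/4}|k|^{-3/2}f\|\le C(\sfN\sfe)^{1/2}$. Thus
\begin{equation}\label{e4}
\|\sfb^{1/2}f\|^2\le C(\sfF^2+\sfN\sfe).
\end{equation}

Adding \eqref{e1}--\eqref{e4} gives
\[
\sfN^2\le C\eta^{1/2}\sfN^2+C_\eta\big(\sfF^2+\sfF\sfN+\sfe^2+\sfe\sfN\big).
\]
We fix a small $\eta$ and use \eqref{e1} once more. This proves the claim. For fixed parameters the form $\mathfrak l$ is bounded, and its adjoint has the same structure with some signs reversed. So it defines an isomorphism of $\BE_\omega$ onto its dual.

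{\bf Step 2.} We insert the weights. Let $\CL_*$ be the operator on the time line defined by $\mathfrak l$. One part of it has constant coefficients. This part consists of the two terms containing $\varsigma$, of $(\rho_++\rho_-)|D|^{-1}(i\omega+\ell)f$, and of $(i\omega+\ell)\Theta$.

The rest is a sum $\sum_j\CL_j$, where $\CL_j$ shifts modes by $j$ and has norm at most $Ce^{-c|j|}$ from $\BE_\omega$ to its dual. For the term $\CR^\pm_{G_0}(i\omega+\ell)f$, this follows from Lemma \ref{lem:op} (3) and $\sfd\ge c\lambda|k|^{-3/2}$. For the other terms it follows from regularity and \eqref{trace}.

Conjugation by $\lambda^\theta\ell^s$ does not affect the constant coefficient part. It multiplies the blocks of $\CL_j$ by $1+O(r|j|(1+|j|)^4)$. Hence, for small $r$, the inverse $\CL_*^{-1}$ is uniformly bounded in the weighted norms as well.

The inverse $\CL_*^{-1}$ is causal. Indeed, suppose that the right-hand side vanishes for $t<t_0$, and mollify in $t$. As in \eqref{e1}, the quantity $\mathfrak m(\Bu,\Bu)$ is nonincreasing for $t<t_0$. It is also integrable in $t$, so it vanishes there. The first row then gives $\tau=0$ for $t<t_0$.

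{\bf Step 3.} We insert the analytic weight. For $t\le1$, we obtain $(\CL_{F_0}\Bu)^\sharp$ from $\CL_*\Bu^\sharp$ by two changes in the blocks $\CL_j$. First, we replace $\ell(k)^{1/2}\ell(k+j)^{1/2}$ by $\ell(k)$. Second, we multiply by
\[
1+\chi(t)\big(e^{(3-t)(\ell(k+j)-\ell(k))}-1\big).
\]
Both changes are causal. Their norm in the weighted spaces is at most $Cr|j|e^{Cr|j|-c|j|}$. For small $r$, a Neumann series gives a bounded causal inverse. It passes to restrictions to $t<1$ and defines $\CS$.
\end{proof}

From now on $r$ is fixed.

\begin{prp}\label{prp:pert}
Suppose that $\tn{g(F)-g(F_0)}\le\eta$ for the finitely many analytic functions $g$ occurring in \eqref{L}. Suppose also that $\alpha-\alpha_0=O(\eta)+\wt\alpha$ with $\|\wt\alpha\|_{\theta+1,s}\le\eta$. If $\eta$ is small, then
\[
\|(\CL_F-\CL_{F_0})\Bu\|_{\BE'}\lesssim\eta\|\Bu\|_\BE .
\]
Moreover, $\|(n,\CP_G^\tr n,0,h)\|_{\BE'}\lesssim\|n\|_\CY+\|h\|_{\theta,s-1/2}$.
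\end{prp}

\begin{proof}
The operator $\CP_G^\tr=\CP^\tr(I-G\QQ_G)$ is controlled by Lemma \ref{lem:op} and the inequality
\[
\|(\ell+\lambda\ell^{-1/2})^{1/2}\CP g\|+\ep\|\nabla\CP g\|\lesssim\|\sfd^{1/2}g\| .
\]
This proves the last assertion, and the corresponding bound for $\CP^\tr_G-\CP^\tr_{G_0}$.

In $\CL_F-\CL_{F_0}$ the capillary terms and the flat parts $|D|^{-1}$ cancel. We estimate the remaining terms.

\emph{Viscous terms.} By \eqref{incl} we have $v\in\CX^s$. By Lemma \ref{lem:alg}, $\ep^2\alpha\CA_F$ maps $\CX^s$ to $\CX'$, and it differs from its value at $F_0$ by $\lesssim\eta$.

\emph{First row.} The term $\rho(G-G_0)\pd_tw$ is $\lesssim\eta\|\Bu\|_\BE$ in $\CZ^s$, which suffices. The norm of $\tau$ is equivalent to that of
\[
\ep^{1/2}H^{\theta-1/4,s}+\ep H^{\theta,s-1/2}.
\]
To see this, split $\tau$ with the causal multiplier $\zeta^{1/2}/(\zeta^{1/2}+\ep|k|)$, where $\zeta=i\omega+\ell$. By \eqref{sob} and Lemmas \ref{lem:prod} and \ref{lem:hardy}, the traces of $G-G_0$ act on this space with norm $\lesssim\eta$. Then \eqref{trace} bounds the term containing $\tau$.

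\emph{Second row.} Both $\pd_tf$ and $\pd_x\tau$ belong to $(\CZ^1)_n$. For $\tau$ we use $\sfb\lesssim\lambda$ here. By Lemma \ref{lem:op}, $\CR^\pm_G-\CR^\pm_{G_0}$ sends them to $(\CZ^{s+1/4})_d$ with a factor $\eta$. The weight of this space is $\lambda^{\theta-1/2}\ell^{s+1/4}|k|^{1/2}$, which dominates $\lambda^\theta\ell^s\sfd^{-1/2}$.

\emph{Third row.} The fields $(G-G_0)w$ and $\CP\pd_x(\CR^\pm_G-\CR^\pm_{G_0})f$ are $\lesssim\eta\|\Bu\|_\BE$ in $\CV^s$. We take their traces by \eqref{trace}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

{\bf Step 1.} We set up a fixed point problem. We seek the solution in the form
\[
F=F^a+\wt F,\qquad V=V^a+v,\qquad v=w+\CP_Gf,\qquad\Theta=\Theta^E+\wt\Theta .
\]
Here $\Bu=(w,f,\tau,\wt\Theta)\in\BE$, and $\wt F\in\CW$ is curl free and continuous across $z=0$. Put $\alpha^a=\alpha(F^a)$, $G^a=G(F^a)$, and
\begin{align*}
n={}&n^a+\rho(G-G^a)\pd_tV^a+\ep^2(\alpha\CA_F-\alpha^a\CA_{F^a})V^a\\
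&+T\rho\big(\alpha Q(F,V)-\alpha^aQ(F^a,V^a)\big),\\
h={}&T\big(S(F,V,\Theta)-S(F^E,V^E,\Theta^E)\big)+\varsigma\pd_x(V_2^a-V_2^E)|_{z=0}.
\end{align*}
Let $\Pi$ be the orthogonal projection of $H^1(\dot\Omega)$ onto the solenoidal fields in $H^1(\Omega)$, for the norm $(\|\ell^{1/2}\cdot\|^2+\ep^2\|\nabla\cdot\|^2)^{1/2}$. It commutes with translations in $x$, so it is bounded on $\CX^s$. Consider the map
\begin{equation}\label{map}
\begin{aligned}
\Bu&\mapsto\CS\Big[(\CL_{F_0}-\CL_F)\Bu+\big(\rho(\pd_tG)\CP_Gf-n,\ -\CP_G^\tr n,\ 0,\ h\big)\Big],\\
\wt F&\mapsto T\int_0^t\big(\alpha K(F,V^a+\Pi v)-\alpha(F^E)K(F^\star,V^a)\big).
\end{aligned}
\end{equation}
The new $\wt F$ is again continuous and curl free.

At a fixed point, the third row of \eqref{L} gives $G_{11}\jmp{v_1}=0$. Hence $\Pi v=v$, and the first two equations of \eqref{red} hold. Let $\phi\in H^1(\Omega)$ be solenoidal, and write $\phi=\phi'+\CP_Gg$ with $g=\phi_2|_{z=0}$. We test the first row with $\phi'$ and the second with $g$, and add. By \eqref{jump}, the terms containing $\tau$ add up to $\int\tau\jmp{(G\phi)_1}=0$. Then \eqref{mass} and Proposition \ref{prp:app} (4) give the last equation of \eqref{red}.

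{\bf Step 2.} We estimate the map on the complex ball
\[
\|\Bu\|_\BE+T^{-1/2}\|\wt F\|_\CW<M\ep^{1/2},
\]
where $M\ge1$ and $MT^{1/2}$ is small. On this ball $\|v\|_{\CX^s}\lesssim M\ep^{1/2}$.

Since $\pd_z\wt F_1=\pd_x\wt F_2$, the trace of $\wt F_1$ is estimated without a negative power of $\ep$:
\begin{equation}\label{al}
\|\wt F_1|_{z=0}\|_{\theta+1,s-1}\lesssim\|\wt F\|_\CW,\qquad\|\alpha-\alpha^a\|_{\theta+1,s}\lesssim\|\wt F\|_\CW .
\end{equation}
The second bound follows from the first because $\alpha$ is independent of $x$. By \eqref{comp}, Proposition \ref{prp:pert} applies with $\eta\lesssim MT^{1/2}$.

Proposition \ref{prp:app} (2) and Lemma \ref{lem:hardy} give $\|F^a-F^\star\|_{\CV^s}\lesssim T\ep^{1/2}$. Let $A(F,V)$ be an expression of order at most one which is linear in $V$, and let $\bar F$ be $F^a$ or $F^\star$. Then
\begin{equation}\label{first}
\|A(F,V^a+v)-A(\bar F,V^a)\|_{\CX^{s-1}}\lesssim M\ep^{1/2}.
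\end{equation}
To see this, estimate $A(F,v)$ in the algebras $\CX^b$. Estimate $A(F,V^a)-A(\bar F,V^a)$ in the algebras $\CV^b$, on which $V^a$ acts by Lemma \ref{lem:alg} (3). The same bound holds with $\Pi v$ in place of $v$.

The expressions $K(F^\star,V^a)$, $\delta\nabla K(F^\star,V^a)$ and $Q(F^a,V^a)$ are $O_2(1)$. Lemma \ref{lem:hardy} therefore controls their products with the differences of $\alpha$, which are bounded by \eqref{al} and Proposition \ref{prp:app} (3). Together with \eqref{first}, this has two consequences:
\begin{itemize}
\item the second component of \eqref{map} has norm at most $C_MT\ep^{1/2}$ in $\CW$;
\item the last term of $n$ has norm at most $C_MT\ep^{1/2}$ in $L_2H^{\theta,s-1/2}$.
\end{itemize}
The bound $C_MT\ep^{1/2}$ also holds for $h$ in $H^{\theta,s-1/2}$. This follows from \eqref{incl}, \eqref{al}, Proposition \ref{prp:app} (3) and Lemma \ref{lem:prod}.

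It remains to treat the terms that are singular at $t=0$. We have $\pd_tV^a=t^{-1}O_\infty(1)$ and $G-G^a\in L_2H^{\theta+1,s-1/2}$. Lemma \ref{lem:hardy} gives
\[
\|(G-G^a)\pd_tV^a\|_{L_2H^{\theta,s-1/2}}\lesssim\|\wt F\|_\CW .
\]
For the viscous term, put $\Xi(F)=\ep\mu\Sigma_F[\nabla(P(F)V^a)]$ and $\wt P=P(F)-P(F^a)$. Then $\Xi(F^a)$ is both $t^{-1/2}O_\infty(1)$ and $t^{-1/2}O_2(1)$. Moreover,
\begin{align*}
\ep^2\langle(\CA_F-\CA_{F^a})V^a,\phi\rangle
={}&\int(\Xi(F)-\Xi(F^a)):\ep\nabla(P\phi)\\
&+\int\Xi(F^a):\ep\nabla(\wt P\phi).
\end{align*}
By Lemmas \ref{lem:hardy} and \ref{lem:alg}, both $\Xi(F)-\Xi(F^a)$ and $\wt P^\tr\Xi(F^a)$ are $\lesssim\|\wt F\|_\CW$ in $L_2H^{\theta,s}$. We also have $\ep\nabla\wt P\in L_2H^{\theta+1/2,s-1/2}$, so its product with $\Xi(F^a)$ lies in $L_2H^{\theta,s-1/2}$ with the same bound. The term containing $\alpha-\alpha^a$ is bounded by \eqref{al} and Lemma \ref{lem:hardy}. Altogether,
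\[
\|n\|_\CY\le(C+C_MT^{1/2})\ep^{1/2}.
\]

Finally, $\pd_tG^a=O_\infty(T)$ and $\|\pd_t(G-G^a)\|_{\CX^{s-1}}\lesssim\|\wt F\|_\CW$. Hence $\rho(\pd_tG)\CP_Gf$ has norm at most $C_MT^{1/2}\ep^{1/2}$ in $L_2H^{\theta,s-1/2}$.

By Propositions \ref{prp:lin} and \ref{prp:pert}, the image of the ball lies in the ball of radius $(C_1+C_MT^{1/2})\ep^{1/2}$, where $C_1\ge1$ is independent of $M$. Take $M=8C_1$. Then take $T$ so small that this radius is at most $M\ep^{1/2}/4$, and that $T\sqrt{\sigma_0}\le r^{3/2}$.

The map \eqref{map} is holomorphic, being composed of bounded multilinear maps and convergent power series. By Cauchy's estimate, it is a contraction with constant $1/3$ on the closed ball of radius $M\ep^{1/2}/4$. It preserves real elements, so its fixed point is real. The choice of $T$ is independent of $\nu$ and $\sigma$.

{\bf Step 3.} We return to physical variables. Now $T$ is fixed, and $\ep$ is comparable to $\nu^{1/2}$. Since $\theta>1/2$, the functions $v$ and $\wt F$ are continuous in $t$ and vanish at $t=0$. They are holomorphic in $|\Im x|<2r$. Also $\pd_tv\in L_2$, by \eqref{incl} and Lemma \ref{lem:op}. By Proposition \ref{prp:app} and \eqref{sob},
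\begin{equation}\label{final}
\begin{gathered}
\sup_{t\le1,\ |\Im x|<3r/2}\|(V-V^E,F-F^E)\|_{L_2(\BR_z)}\lesssim\ep^{1/2},\\
\|(V,F)\|_{L_\infty}\lesssim1,\qquad\|\nabla(V,F)\|_{L_2((0,1)\times\Omega)}\lesssim\ep^{-1/2}.
\end{gathered}
\end{equation}
Moreover $F$ is uniformly close to $F_0$. Section 3 therefore gives a solution of \eqref{NS}, and (1) follows from \eqref{final}.

The field $\sfv$ depends only on $F_1$ and $V_2$. Their $z$-derivatives are the $x$-derivatives of $F_2$ and $-V_1$. So \eqref{final} and the Sobolev inequality in $z$ give
\[
\|\Phi-\Phi^E\|_{L_2\cap L_\infty(\BR_z)}\lesssim\ep^{1/2}\qquad(|\Im x|<r).
\]
The two physical times $T\int_0^t\alpha(F)$ and $T\int_0^t\alpha(F^E)$ differ by $\lesssim\ep^{1/2}$. At $t=1$ both exceed $T_*:=T\alpha_0/2$. The functions $U^E$ and $\Phi^E$ are Lipschitz in $t$ in the norms just used. Hence the same estimates hold when the two solutions are compared at equal physical times. This proves (2), and the bound for $U-U^E$ in (3).

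Extend $u^E|_{\Omega^E_\pm}$ to Lipschitz functions $u^E_\pm$ on $\Omega$. Then
\[
\|u^\nu-u_\pm^E\|_{L_2(\Omega_\pm^\nu)}\lesssim\|U-U^E\|+\|\Phi-\Phi^E\|\lesssim\nu^{1/4}.
\]
The symmetric difference of $\Omega_\pm^\nu$ and $\Omega^E_\pm$ has area $\lesssim\nu^{1/4}$, and both velocities are bounded. This proves the rest of (3).

Finally, $\jmp U=0$. The trace inequality for $U-U^E$ therefore yields
\[
\int_0^{T_*}\|\jmp{U^E}\|^2_{L_2(\BT)}\,dt'\lesssim\sup_{t'\le T_*}\|U-U^E\|\,\big(1+\|\nabla u^\nu\|_{L_2((0,T_*)\times\Omega)}\big).
\]
The two factors on the right are $\lesssim\nu^{1/4}$ and $\lesssim\nu^{-1/4}$, respectively. If the left side is positive, neither factor can be of smaller order. This gives (4), and Theorem \ref{thm:main} is proved. \qed

\end{document}
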